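\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Fw}{F^{\mathrm w}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

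\title[Anomalous entropy production for Vlasov--Maxwell--Landau]{Anomalous entropy production in the collisionless limit of the Vlasov--Maxwell--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that the entropy produced by Coulomb collisions in the unforced, non-relativistic Vlasov--Maxwell--Landau system need not vanish with the collision rate. This realises the dissipative anomaly conjectured in the theory of kinetic plasma turbulence. The anomaly occurs on arbitrarily short time intervals, for every smooth, positive and rapidly decaying initial state with planar symmetry, after an arbitrarily small H\"older perturbation of the electromagnetic field. The data may be large and do not depend on the collision rate. The proof combines a cascade of wave--particle resonances with wave packet estimates along rough trajectories, which control the self-consistent field uniformly in the collision rate.
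\end{abstract}

\maketitle

\section{Introduction}

A basic question about hot and dilute plasmas is how they can heat irreversibly when collisions are very rare. Let $f=f(t,x,v)\ge0$ be the density of particles at position $x\in\T^3=(\R/2\pi\Z)^3$ with velocity $v\in\R^3$, and let $F=(E,B)$ be the electromagnetic field. The Vlasov--Maxwell--Landau system with collision rate $\nu>0$ reads
\begin{gather}
 \partial_tf+v\cdot\nabla_xf+(E+v\times B)\cdot\nabla_vf
 =\nu\,\nabla_v\cdot\bigl(A[f]\nabla_vf-b[f]f\bigr),\label{eq:vlasov}\\
 \partial_tE=\nabla\times B-J,\qquad \partial_tB=-\nabla\times E,\label{eq:maxwell}\\
 \nabla\cdot E=\rho-\bar\rho,\qquad \nabla\cdot B=0.\label{eq:gauss}
\end{gather}
Here $\rho=\int f\dd v$, $J=\int vf\dd v$, the constant $\bar\rho$ is the mean of $\rho$, and
\[
 A[f]=\frac{\Pi(v)}{|v|}*_vf,\qquad b[f]=\nabla_v\cdot A[f],\qquad
 \Pi(v)=\mathrm{Id}-\frac{v\otimes v}{|v|^2}.
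\]
The functional $\cH(f)=\iint f\log f$ decreases at the rate $\nu\cD(f)$, where
\[
 \cD(f)=\frac12\iiint
 \frac{\bigl|\Pi(v-w)\bigl(\nabla\log f(v)-\nabla\log f(w)\bigr)\bigr|^2}{|v-w|}
 f(v)f(w)\dd w\dd v\dd x .
\]
Smooth solutions of the limiting Vlasov--Maxwell system conserve $\cH$. One asks whether velocity gradients can nevertheless grow so fast that the entropy production $\nu\cD(f^\nu)$ survives as $\nu\to0$.

That it does was proposed by Krommes and Hu \cite{KH}, and developed by Schekochihin et al.\ \cite{Sch} into a theory of entropy cascade in phase space. Eyink \cite[Section II.D]{Ey} formulated the conjecture for the non-relativistic Vlasov--Maxwell--Landau equations. Taking it as a hypothesis, he derived the singularities that solutions must then have. Bardos, Besse and Nguyen \cite{BBN} proved corresponding conditions of Onsager type under which entropy is conserved. The cascade has been computed in models with a prescribed random electric field \cite{AS,Nas}.

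The problem is tied to the low regularity of the field. The weak solutions of the Vlasov--Maxwell system constructed by DiPerna and Lions \cite{DL} have fields in $L^2$, for which the usual theory of renormalised solutions is not available; see \cite[Chapter 4]{ASR}. In the positive direction, a flow exists for bounded forces in $H^{3/4}$ by work of Champagnat and Jabin \cite{CJ}, and Jabin and Masmoudi \cite{JM} constructed flows for relativistic particles in rough electromagnetic fields.

More is known about the analogous question for fluids. Anomalous dissipation of a passive scalar was established in \cite{DEIJ,CCS,AV,JS}, and Bru\`e and De Lellis \cite{BD} obtained it for the Navier--Stokes equations with a force. In these works one is free to design either the advecting field or the force. In \eqref{eq:vlasov}--\eqref{eq:gauss} only the initial state can be chosen.

\medskip

In this paper we prove that the anomaly occurs. Take any smooth, positive and rapidly decaying initial state with planar symmetry, for instance a Maxwellian with zero field. We add to the field a fixed vacuum wave that is arbitrarily small in a H\"older norm. Theorem \ref{thm:main} gives solutions $(f^\nu,F^\nu)$ on a time interval independent of $\nu$ such that
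\begin{equation}\label{eq:anomaly}
 \liminf_{\nu\to0}\ \nu\int_0^t\cD(f^\nu)\dd s>0
 \qquad\text{for every $t>0$ in this interval.}
\end{equation}
In fact \eqref{eq:anomaly} holds for every family of solutions with these data that obeys uniform pointwise bounds, and this part needs no symmetry. We know of no earlier proof of a dissipative anomaly for the Landau collision operator.

The mechanism is resonance. A light wave with direction $n$ gives a kick to a particle when its velocity crosses the plane $n\cdot v=1$, and the kick depends on the phase of the wave. This is the classical scattering on a resonance, see \cite{Ne}. We superpose waves whose resonant planes accumulate, so that an accelerated particle crosses infinitely many of them in finite time. Read backwards in time, the kicks amplify an arbitrarily weak collisional noise to a fixed size. This is converted into dissipation by the fluctuation--dissipation identity of Drivas and Eyink \cite{DE}, as in \cite{JS}.

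The main obstacle is the field radiated by the plasma itself. The resonances destroy every uniform bound on $\nabla_vf^\nu$, so the radiated field is rough and might accelerate particles without limit. We never bound this field pointwise. We bound its wave packets, and then its integral along every trajectory with H\"older continuous velocity. The structure of the Lorentz force makes the second bound linear in the size of the trajectory, and this closes the estimates.

Section \ref{sec:tools} collects the facts on weak solutions, plane waves and wave packets that we need. In Section \ref{sec:exist} we construct solutions uniformly in $\nu$. In Section \ref{sec:lower} we prove a lower bound for the Vlasov operator that does not refer to a particular collision operator. Section \ref{sec:main} contains the main theorem.

We write $\jb v=1+|v|$ and $\cL(F,v)=E+v\times B$. A vector is horizontal if it is orthogonal to $e_3$, and $n^\perp=e_3\times n$. Throughout, $T_0\le1$, and $f_0\in C^1(\T^3\times\R^3)$ is a positive function such that $\jb v^pf_0$ is bounded for every $p$. The constants $c,C$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, may depend on the data but never on $\nu$.

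\section{Weak solutions, plane waves and wave packets}\label{sec:tools}

\subsection{Weak solutions}

Equations are understood in the sense of distributions, and solutions are taken weakly continuous in time. We work with densities that satisfy
\begin{equation}\label{eq:bounds}
 \mu\mathbf 1_{\{|v|\le1\}}\le f\le M\jb v^{-10}.
\end{equation}
A \emph{bounded family} is a family $(f^\nu,F^\nu)$, $0<\nu\le1$, of solutions of \eqref{eq:vlasov}--\eqref{eq:gauss} on a common interval $[0,T_0]$ and with common initial data, such that $F^\nu\in C([0,T_0];L^2)$, $\nabla_vf^\nu\in L^2$, and \eqref{eq:bounds} holds with $\mu,M>0$ independent of $\nu$.

If $f$ satisfies \eqref{eq:bounds}, then $A=A[f]$ and $b=b[f]$ satisfy
\begin{equation}\label{eq:coeff}
 c\jb v^{-3}\,\mathrm{Id}\le A\le C\,\mathrm{Id},\qquad b=\nabla_v\cdot A,\qquad
 |b|+|\nabla_v\cdot b|\le C .
\end{equation}
Indeed, $\nabla_v\cdot b[f]=-8\pi f$, and $\int_{|w|\le1/2}|\omega\times(v-w)|^2\dd w\gtrsim1$ for every unit vector $\omega$.

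\begin{lemma}\label{lem:chain}
Let $F\in L^2_{t,x}$, $|h|\le C\jb v^{-10}$ and $\nabla_vh,S\in L^2$, and assume that
\begin{equation}\label{eq:source}
 \partial_th+v\cdot\nabla_xh+\cL(F,v)\cdot\nabla_vh=\nabla_v\cdot S .
\end{equation}
If $\beta\in C^2(\R)$ and $\beta(0)=\beta'(0)=0$, then
\[
 \iint\beta(h(t))-\iint\beta(h(0))=-\int_0^t\!\iint\beta''(h)\nabla_vh\cdot S .
\]
\end{lemma}

\begin{proof}
We have $(\partial_t+v\cdot\nabla_x)h=\nabla_v\cdot S'$ with $S'=S-\cL(F,v)h\in L^2$. A mollification $h_\epsilon$ in $x$ lies in $L^2_{t,x}H^1_v$, and $\partial_th_\epsilon\in L^2_{t,x}H^{-1}_v$. The parabolic chain rule gives the identity for $(h_\epsilon,S'_\epsilon)$, and we let $\epsilon\to0$. The force does not contribute, because $\nabla_v\cdot\cL=0$ and $\beta''(h)h\nabla_vh$ is a gradient in $v$.
\end{proof}

\begin{lemma}\label{lem:H}
Let $f$ satisfy \eqref{eq:bounds} and $\nabla_vf\in L^2$. Assume that $f$ solves \eqref{eq:source} with $F\in L^2_{t,x}$ and $S=\nu(A\nabla_vf-bf)$, where $0<\nu\le1$ and $A,b$ satisfy \eqref{eq:coeff}. Then $\nu\|\nabla_vf\|_{L^2}^2\le C$. If $A=A[f]$, then moreover
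\begin{equation}\label{eq:H}
 \cH(f(0))-\cH(f(t))=\nu\int_0^t\cD(f)\dd s,\qquad
 \cD(f)\ge c\|\nabla_vf\|_{L^2_{x,v}}^2-C .
\end{equation}
\end{lemma}

\begin{proof}
Mass is conserved, since $S=\nu(\nabla_v\cdot(Af)-2bf)$ and $f$ decays. Hence Lemma \ref{lem:chain} extends to $\beta(r)=\int_0^r\log(s+\epsilon)\dd s$, which is $O(\sqrt r)$ on $[0,M]$ uniformly in $\epsilon\le1$. We integrate the term containing $b$ by parts and let $\epsilon\to0$. Monotone and dominated convergence give
\[
 \cH(f(0))-\cH(f(t))
 =\nu\int_0^t\!\iint\Bigl(\frac{A\nabla_vf\cdot\nabla_vf}{f}+f\,\nabla_v\cdot b\Bigr).
\]
The left-hand side is bounded, and $A/f\ge c\jb v^7\,\mathrm{Id}$. This proves the first claim and shows that $\nabla_vf\in L^1_v\cap L^2_v$ for almost all $(t,x)$. We may therefore expand the square in $\cD$, which gives $\cD(f)=\iint(A[f]\nabla_vf\cdot\nabla_vf/f-8\pi f^2)$. Now \eqref{eq:H} follows.
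\end{proof}

The next statement is a non-optimal form of the averaging lemma of \cite{DL}.

\begin{lemma}\label{lem:avg}
Let $|f|\le M\jb v^{-10}$ and $(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot S$ on $[0,T_0]$, with $\|S\|_{L^2}\le M$. If $|\psi|+|\nabla\psi|\le\jb v$, then $\|\int\psi f\dd v\|_{L^2_tH^{1/10}_x}\lesssim M$.
\end{lemma}

\begin{proof}
It suffices to bound the part with spatial frequencies $k\le|\xi|<2k$ by $CMk^{-1/8}$ in $L^2_{t,x}$. Set $\ell_0=k^{-3/4}$. The times $t<\ell_0$ contribute $O(Mk^{-3/8})$. At a cost $O(Mk^{-3/5})$ we may cut off $\psi$ at $|v|\approx k^{1/10}$, so that $\|\psi\|_{H^1}\lesssim k^{1/4}$. For $0<\ell<\ell_0<t$ the Fourier coefficients in $x$ satisfy
\[
 \int\psi\hat f(t)\dd v=\int\psi e^{-i\ell\xi\cdot v}\hat f(t-\ell)\dd v
 -\int_0^\ell\!\int\nabla_v(\psi e^{-ir\xi\cdot v})\cdot\hat S(t-r)\dd v\dd r .
\]
We take the $L^2$ norm in $(t,\xi)$ and the quadratic mean in $\ell$. By Plancherel's theorem in $\ell$, the first term contributes at most $C(k\ell_0)^{-1/2}\|\jb v^3f\|_{L^2}\lesssim Mk^{-1/8}$. The second contributes at most $CMk^{1/4}k\ell_0^2=CMk^{-1/4}$.
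\end{proof}

\subsection{Resonant plane waves}\label{sec:waves}

For a horizontal unit vector $n$ let $\pi(n)=(n^\perp,e_3)$. Every field $h(n\cdot x-t)\pi(n)$ solves the Maxwell equations in vacuum, and its Lorentz force is $h(n\cdot x-t)P_n(v)$ with
\begin{equation}\label{eq:P}
 P_n(v)=(1-n\cdot v)\,n^\perp+(n^\perp\cdot v)\,n .
\end{equation}

We fix a point $(x_*,v_*)$ and a horizontal unit vector $e=\zeta/|\zeta|$, $\zeta\in\Z^3$, such that
\begin{equation}\label{eq:point}
 e\cdot v_*=1,\qquad \beta_*:=e^\perp\cdot v_*\ne0,\qquad
 e\cdot\nabla_vf_0(x_*,v_*)\ne0 .
\end{equation}
Such a choice exists. As $f_0$ is positive and decays, its horizontal velocity gradient is nonzero at some point with $v_1^2+v_2^2>1$. The two horizontal unit vectors with $e\cdot v=1$ are linearly independent, so one of them satisfies \eqref{eq:point}. A small rotation of $e$ and $v$ makes the direction rational.

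Let $\delta=1/200$ and $\varsigma\in\{\pm1\}$. For $j\ge1$ we define
\begin{gather*}
 p_j=2^{j^3},\qquad q_j=\lceil p_j^{1/2+\delta}\rceil,\qquad
 \xi_j=p_j\zeta+\varsigma q_j\zeta^\perp,\qquad k_j=|\xi_j|,\qquad n_j=\xi_j/k_j,
\end{gather*}
and, given $j_0\ge2$,
\begin{equation}\label{eq:Fw}
 \Fw(t,x)=\sum_{j\ge j_0}a_jk_j^{1/2}\cos\bigl(k_j(n_j\cdot x-t)\bigr)\pi(n_j),
 \qquad a_j=\frac{16^j}{q_{j-1}} .
\end{equation}
We call $F_0=G_0+\Fw(0)$ a \emph{resonant field} if $G_0$ is smooth and
\[
 g:=\cL(F_0(x_*),v_*),\qquad \alpha_*:=e\cdot g\qquad\text{satisfy}\qquad
 \varsigma\alpha_*\beta_*>0 .
\]
In this case we set $\tau_j=|\beta_*/\alpha_*|\,q_j/p_j$ and $Y(v)=(1-e\cdot v)/\alpha_*$.

For quantities indexed by $j$ we write $u\lessapprox u'$ if $u\le2^{Cj^2}u'$. Such factors are eventually smaller than any positive power of $k_j$. The definitions give the following properties.
\begin{enumerate}[itemsep=0.15cm]
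 \item[\textbf{(W1)}] We have $k_j\approx2^{j^3}$, $\tau_j\approx k_j^{-1/2+\delta}$, $k_j\tau_j\approx q_j$ and $\tau_j\lessapprox\tau_{j+1}\lesssim4^{-j}\tau_j$.
 \item[\textbf{(W2)}] We have $k_j^{-1/2-\delta}\lesssim a_j\lessapprox k_j^{-1/2-\delta}$.
 \item[\textbf{(W3)}] For every $\alpha\in(0,\delta)$ we have $\Fw\in C^\alpha_{t,x}$, and its norm tends to $0$ as $j_0\to\infty$.
 \item[\textbf{(W4)}] If $|v-v_*|\le1$, then
 \[
  n_j\cdot v-1=-\alpha_*\bigl(Y(v)-\tau_j\bigr)+O\bigl(\tau_j|v-v_*|+\tau_j^2\bigr).
 \]
\end{enumerate}
Thus $Y(v)$ is roughly the time that a particle needs to reach the plane $e\cdot v=1$, and it is in resonance with the $j$-th wave when $Y\approx\tau_j$.

\subsection{Wave packets along rough trajectories}

A state is \emph{planar} if it is independent of $x_3$, $f$ is even in $v_3$, $E$ is horizontal and $B$ is parallel to $e_3$. Its current is then horizontal. In this subsection all states are planar and frequencies $\xi$ lie in $\R^2$.

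We use the second dyadic decomposition of Seeger, Sogge and Stein \cite{SSS}; see \cite[Chapter IX, \S4]{St}. For dyadic $k\ge1$ let $\Theta_k$ consist of $\lceil10k^{1/2}\rceil$ equally spaced horizontal unit vectors, and write $n_\xi=\xi/|\xi|$. A symbol $\chi$ is \emph{adapted to} $(k,n)$, where $n\in\Theta_k$, if it is supported in $\{k/2\le|\xi|\le2k,\ |n_\xi-n|\le k^{-1/2}\}$ and
\[
 |(n\cdot\nabla)^i(n^\perp\cdot\nabla)^l\chi|\le k^{-i-l/2},\qquad i+l\le3 .
\]
There is a partition of unity $(\chi_{k,n})$ on $\{|\xi|\ge1\}$ by bounded multiples of adapted symbols. Up to a constant, adaptedness is preserved under multiplication by the components of
\begin{equation}\label{eq:mult}
 \frac{k}{n\cdot\xi},\quad \frac{n^\perp\cdot\xi}{k^{1/2}},\quad n_\xi,\quad
 k^{1/2}(n_\xi-n),\quad |\xi|-n\cdot\xi,\quad e^{-it(|\xi|-n\cdot\xi)}\quad(|t|\le1).
\end{equation}
Integration by parts therefore bounds the kernel of $\chi(\xi)e^{-it|\xi|}$ on $\R^2$ by\begin{equation}\label{eq:kernel}
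 Ck^{3/2}\bigl(1+k|n\cdot x-t|+k^{1/2}|n^\perp\cdot x|\bigr)^{-3},
\end{equation}
which has integral $O(1)$. For a current $J$ on $[0,T_0]$ we set
\begin{gather*}
 \cW_\chi J(t,x)=\sum_{\xi\in\Z^2}\int_0^t\chi(\xi)e^{i\xi\cdot x-i(t-s)|\xi|}\hat J(s,\xi)\dd s,\\
 \|J\|_*=\sup\bigl\{k^{0.29}\|\cW_\chi J\|_{L^\infty}:
 k\text{ dyadic},\ n\in\Theta_k,\ \chi\text{ adapted to }(k,n)\bigr\}.
\end{gather*}

A \emph{trajectory} is a continuous curve $(X,V)$, defined on a subinterval of $[0,T_0]$, with $\dot X=V$. We write $[V]$ for the H\"older seminorm of order $3/7$, and
\[
 \Lambda=\sup\jb V+[V].
\]
Functions of $(t,x)$ that are integrated along a trajectory are evaluated at $(s,X_s)$.

\begin{lemma}\label{lem:nonres}
Let $\phi=k^{-1}n\cdot\nabla_x\Phi$, and assume that
\begin{equation}\label{eq:envelope}
 |\Phi|+|\phi|+k^{-1/2}\bigl(|n^\perp\cdot\nabla_x\Phi|+|(\partial_t+n\cdot\nabla_x)\Phi|\bigr)
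 \le\Omega(t,x).
\end{equation}
Let $(X,V)$ be a trajectory, $y_s=n\cdot V_s-1$ and $\kappa\ge\Lambda k^{-3/10}$. If $I=[s_0,s_1]$ has length at most $k^{-7/10}$, then $\osc_IV\le\kappa$ and, for every $r\in I$,
\[
 \Bigl|\int_I\phi\dd s\Bigr|\lesssim\frac1{|y_r|+\kappa}
 \Bigl(\frac{\Omega(s_0,X_{s_0})+\Omega(s_1,X_{s_1})}{k}+\kappa\int_I\Omega\dd s\Bigr).
\]
\end{lemma}

\begin{proof}
The first claim is clear. Along the trajectory,
\[
 \frac{\mathrm d}{\mathrm ds}\Phi=ky_s\phi+(\partial_t+n\cdot\nabla_x)\Phi
 +(n^\perp\cdot V_s)\,n^\perp\cdot\nabla_x\Phi=ky_r\phi+O(k\kappa\Omega).
\]
We integrate over $I$, divide by $k$, and add the inequality $\kappa|\int_I\phi|\le\kappa\int_I\Omega$.
\end{proof}

\begin{lemma}\label{lem:force}
Let $M\ge1$, and let $\rho,J$ be smooth in $x$ with
\[
 \partial_t\rho+\nabla\cdot J=0,\qquad |\rho|+|J|\lesssim M,\qquad \|J\|_*\le1 .
\]
Let $F$ solve \eqref{eq:maxwell} with $F(0)=0$. Then every trajectory satisfies
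\[
 \Bigl|\int_{s_0}^{s_1}\cL(F,V_s)\dd s\Bigr|\lesssim M\Lambda|s_1-s_0|^{3/4}.
\]
\end{lemma}

\begin{proof}
The mean of $F$ and its longitudinal part $\nabla\Delta^{-1}(\rho(t)-\rho(0))$ are $O(M)$. Diagonalising \eqref{eq:maxwell}, we find that the rest of $F$ equals
\[
 -\operatorname{Re}\sum_{\xi\ne0}\int_0^te^{i\xi\cdot x-i(t-s)|\xi|}
 \bigl(n_\xi^\perp\cdot\hat J(s,\xi)\bigr)\pi(n_\xi)\dd s .
\]
We insert the partition of unity and replace $\pi(n_\xi)$ by $\pi(n)$ in the piece $(k,n)$. By \eqref{eq:mult} the error is $O(k^{-0.79})$, which is summable over $n\in\Theta_k$ and $k$.

It remains to treat the fields $\phi_{k,n}\pi(n)$, where $\phi_{k,n}$ is a bounded linear combination of components of terms $\cW_\chi J$. Multiplying the symbols by $k/(in\cdot\xi)$ gives $\Phi$ with $\phi_{k,n}=k^{-1}n\cdot\nabla_x\Phi$. By \eqref{eq:mult}, condition \eqref{eq:envelope} holds with the constant $\Omega=CMk^{-0.29}$. Here the time derivative also produces terms $\chi(D)J$, which are $O(M)$ and hence at most $k^{1/2}\Omega$.

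Let $\kappa=\Lambda k^{-3/10}$ and $|v|\le\Lambda$. We claim that
\begin{equation}\label{eq:null}
 \sum_{n\in\Theta_k}\frac{|P_n(v)|}{|n\cdot v-1|+\kappa}\lesssim k^{1/2}\log(2k).
\end{equation}
Regard $y=n\cdot v-1$ as a function of the angle $\vartheta$ of $n$. Then $y'=n^\perp\cdot v$, so $|P_n(v)|\le|y|+|y'|$ by \eqref{eq:P}. Both $y$ and $y'$ vary by $O(\kappa)$ between neighbouring points of $\Theta_k$. The sum is thus at most $Ck^{1/2}\int_0^{2\pi}(1+|y'|/(|y|+\kappa))\dd\vartheta$. Since $y$ has two arcs of monotonicity and $|y|\le2\Lambda$, we obtain \eqref{eq:null}.

Let $\ell=s_1-s_0$. We divide $[s_0,s_1]$ into at most $1+\ell k^{7/10}$ intervals of length at most $k^{-7/10}$. On each of them we freeze $P_n(V_s)$, with an error at most $\kappa$, and apply Lemma \ref{lem:nonres} and \eqref{eq:null}. This gives
\[
 \sum_{n\in\Theta_k}\Bigl|\int_{s_0}^{s_1}\phi_{k,n}P_n(V_s)\dd s\Bigr|
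 \lesssim Mk^{0.21}\log(2k)\bigl(k^{-1}+\Lambda k^{-3/10}\ell\bigr).
\]
The left-hand side is also trivially $O(M\Lambda k^{0.21}\ell)$. We use the trivial bound for $k\le1/\ell$ and the other one for $k>1/\ell$, and sum over $k$.
\end{proof}

\section{Existence uniformly in the collision rate}\label{sec:exist}

We begin by showing that bounded families exist for rough fields. No smallness is assumed.

\begin{theorem}\label{thm:exist}
Let $(f_0,F_0)$ be planar and satisfy \eqref{eq:gauss}. Assume that the solution $F^{\mathrm{vac}}$ of \eqref{eq:maxwell} with $J=0$ and datum $F_0$ is bounded on $[0,1]\times\T^3$. Then there is a bounded family with initial data $(f_0,F_0)$.
\end{theorem}

\begin{remark}
The local theory for the non-relativistic Vlasov--Maxwell system \cite{De}, and the theory of \eqref{eq:vlasov}--\eqref{eq:gauss} near equilibrium \cite{Du}, propagate several derivatives of $f$ and $F$. No bound on derivatives enters here. Planarity is used only through the wave packet estimates.
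\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
\textbf{Step 1: a regularised problem.}
Choose $M\ge1$ with $|F^{\mathrm{vac}}|\le M$ and $f_0\le2^{-31}M\jb v^{-10}$, and let $\mu=\frac12\min_{|v|\le12}f_0$. We shall decrease $T_0$ finitely many times, depending only on $M$ and $f_0$. Let $\cK$ be the set of planar densities on $[0,T_0]$ that satisfy \eqref{eq:bounds} and
\[
 \partial_t\rho+\nabla\cdot J=0,\qquad \rho(0)=\int f_0\dd v,\qquad \|J\|_*\le1 .
\]
It is convex and weakly compact in $L^2$, and it contains $\frac12(f_0(x,v)+f_0(x,-v))$.

Fix $0<\nu\le1$ and $0<\lambda\le\frac12$. Given $h\in\cK$, solve \eqref{eq:maxwell} with the current of $h$ and the datum $F_0$, and let $F_\lambda$ be the mollification of this field in $x$ at scale $\lambda$. Extend $h$ by $f_0$ outside $[0,T_0]$, and let $h_\lambda$ be its mollification in all variables. We use nonnegative radial mollifiers. Then $A=A[h_\lambda]+\lambda\,\mathrm{Id}$ and $b=b[h_\lambda]$ satisfy \eqref{eq:coeff} uniformly. Let $f$ solve the linear problem
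\begin{equation}\label{eq:linear}
 \partial_tf+v\cdot\nabla_xf+\cL(F_\lambda,v)\cdot\nabla_vf
 =\nu\,\nabla_v\cdot(A\nabla_vf-bf),\qquad f(0)=f_0 .
\end{equation}
Its coefficients are smooth in $(x,v)$ and grow at most linearly. By the standard linear theory, $f$ is bounded and planar, $\nabla_vf\in L^2$, and $f$ has two stochastic representations; see \cite{Ku}. (To reduce to globally Lipschitz coefficients, one cuts off the magnetic force radially in $v$ and removes the cut-off afterwards.)

First, $f(t)/\|f_0\|_{L^1}$ is the law of the solution of
\begin{equation}\label{eq:sde}
 \mathrm dX=V\dd t,\qquad \mathrm dV=\cL(F_\lambda,V)\dd t+\mathrm d\cN,\qquad
 \mathrm d\cN=2\nu b\dd t+\sqrt{2\nu A}\dd W,
\end{equation}
with initial law $f_0/\|f_0\|_{L^1}$. Second, the right-hand side of \eqref{eq:linear} equals $\nu A:\nabla_v^2f+8\pi\nu h_\lambda f$, so the Feynman--Kac formula gives
\begin{equation}\label{eq:FK}
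 f(t,x,v)=\EE\Bigl[f_0(X_0,V_0)\exp\Bigl(8\pi\nu\int_0^th_\lambda(s,X_s,V_s)\dd s\Bigr)\Bigr].
\end{equation}
In \eqref{eq:FK} the trajectory ends at $(X_t,V_t)=(x,v)$ and satisfies the first two equations of \eqref{eq:sde}, where $\cN$ is now a backward martingale with covariance $2\nu A\dd t$.

\smallskip
\noindent\textbf{Step 2: pointwise bounds.}
In both representations, the Burkholder inequality and Kolmogorov's criterion give $\|[\cN]\|_{L^p(\PP)}\le C_pT_0^{1/14}$ for all $p<\infty$. We take $T_0$ so small that this norm is at most $1$ for $p=10$. Mollification in $x$ does not increase $\|J\|_*$. Lemma \ref{lem:force} and the bound on $F^{\mathrm{vac}}$ therefore yield
\[
 [V]\le[\cN]+CMT_0^{3/4-3/7}\Lambda .
\]
Moreover $\Lambda$ is finite almost surely, and $\Lambda\le\jb{V_r}+2[V]$ for any time $r$. For small $T_0$ we conclude that
\begin{equation}\label{eq:Lambda}
 \Lambda\le2\jb{V_r}+4[\cN]\qquad\text{for every }r .
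\end{equation}

Apply this to \eqref{eq:FK}. With $r=0$ we get $\jb v\le4\jb{V_0}(1+[\cN])$. If $e^{8\pi MT_0}\le2$, it follows that
\[
 f(t,x,v)\le2\cdot2^{-31}M\cdot4^{10}\,\EE(1+[\cN])^{10}\,\jb v^{-10}\le M\jb v^{-10}.
\]
If $|v|\le1$, then $r=t$ gives $|V_0|\le12$ whenever $[\cN]\le2$. This event has probability at least $\frac12$, so $f(t,x,v)\ge\mu$. Thus $f$ satisfies \eqref{eq:bounds}. The continuity equation follows by integrating \eqref{eq:linear} in $v$.

\smallskip
\noindent\textbf{Step 3: wave packet bounds.}
Let $J$ be the current of $f$, let $\chi$ be adapted to $(k,n)$, and fix $(t,x)$. Using \eqref{eq:sde}, we write
\[
 \cW_\chi J(t,x)=C\,\EE\int_0^t\phi(s,X_s)V_s\dd s,
\]
where $\phi(s,x')$ is the periodised kernel of $\chi e^{-i(t-s)|\xi|}$, evaluated at $x-x'$. By \eqref{eq:mult} and \eqref{eq:kernel}, $\phi$ satisfies the assumptions of Lemma \ref{lem:nonres} with an envelope for which $\Omega\lesssim k^{3/2}$ and $\int\Omega(s,x')\dd x'\lesssim1$. In particular, $|\cW_\chi J|\lesssim T_0$.

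Put $\epsilon=1/500$ and $\kappa=k^{\epsilon-3/10}$. By \eqref{eq:Lambda} and the decay of $f_0$, all moments of $\Lambda$ are bounded. Hence the event $\{\Lambda>k^\epsilon\}$ contributes $O(k^{-1})$. We divide $[0,t]$ by $O(k^{7/10})$ points $s_l$ into intervals of length at most $k^{-7/10}$. On the event $\{\Lambda\le k^\epsilon\}$ we freeze $V$ on each interval and apply Lemma \ref{lem:nonres}. Since $|y|+\kappa$ varies at most by a factor $2$ on each interval, we obtain
\[
 \Bigl|\int_0^t\phi V_s\dd s\Bigr|\lesssim
 k^{\epsilon-1}\sum_l\frac{\Omega(s_l,X_{s_l})}{|y_{s_l}|+\kappa}
 +k^\epsilon\kappa\int_0^t\frac{\Omega}{|y_s|+\kappa}\dd s+\kappa\int_0^t\Omega\dd s .
\]
The bound $f\le M\jb v^{-10}$ gives
\[
 \EE\,\Omega(s,X_s)\lesssim1,\qquad
 \EE\,\frac{\Omega(s,X_s)}{|y_s|+\kappa}\lesssim\log(2k).
\]
Consequently $|\cW_\chi J|\lesssim\min\{T_0,k^{-0.295}\}$. For small $T_0$ this implies $\|J\|_*\le1$, and so $f\in\cK$.

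\smallskip
\noindent\textbf{Step 4: removal of the regularisation.}
Weak convergence of $h$ in $\cK$ implies locally uniform convergence of the mollified coefficients and of their derivatives in $(x,v)$. By \eqref{eq:FK} it implies pointwise convergence of $f$. The Schauder--Tychonoff theorem gives a fixed point $f^{(\lambda)}\in\cK$.

By Lemma \ref{lem:H}, $\nu\|\nabla_vf^{(\lambda)}\|_{L^2}^2\le C$. The fields are bounded in $L^\infty_tL^2_x$ because the currents are bounded. Hence Lemma \ref{lem:avg} applies uniformly in $\lambda$, with $S=\nu(A\nabla_vf-bf)-\cL(F_\lambda,v)f$. The Maxwell evolution is unitary on every $H^s$. Therefore $F-F^{\mathrm{vac}}$ is bounded in $L^\infty_tH^{1/10}_x$, and its time derivative is bounded in $L^\infty_tH^{-1}_x$. Along a subsequence $\lambda\to0$ the fields converge in $C_tL^2_x$, while $f^{(\lambda)}$ and $\nabla_vf^{(\lambda)}$ converge weakly.

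By Lemma \ref{lem:avg} and the Aubin--Lions lemma, velocity averages of $f^{(\lambda)}$ against test functions converge strongly in $L^2_{t,x}$. The kernels of $A[\cdot]$ and $b[\cdot]$ are locally integrable and bounded at infinity, so \eqref{eq:bounds} shows that the coefficients $A$ and $b$ converge strongly in $L^2_{\mathrm{loc}}$. We can thus pass to the limit in \eqref{eq:linear}. The constraints \eqref{eq:gauss} follow from the continuity equation. As $T_0,\mu,M$ do not depend on $\nu$, the limits form a bounded family.
\end{proof}

\section{A lower bound for the Vlasov operator}\label{sec:lower}

We now exploit the resonances. In this section no symmetry is assumed. The field consists of the waves \eqref{eq:Fw} and a perturbation $G$, of which we know only a small amount of Sobolev regularity.

\begin{theorem}\label{thm:lower}
Let $F_0=G_0+\Fw(0)$ be a resonant field, and let $K>0$ and $0<t_0\le1$. There are $c,\nu_0>0$ with the following property. Let $F=\Fw+G$ on $[0,t_0]$, where
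\begin{equation}\label{eq:G}
 G(0)=G_0,\qquad \|G\|_{L^\infty_tH^{1/10}_x}+\|\partial_tG\|_{L^\infty_tH^{-1}_x}\le K .
\end{equation}
Let $f$ solve \eqref{eq:source} on $[0,t_0]$ with $f(0)=f_0$, $\jb v^{10}f\in L^\infty$ and $\nabla_vf,S\in L^2$. Then
\begin{equation}\label{eq:lower}
 \nu\|\nabla_vf\|_{L^2}^2+\nu^{-1}\|S\|_{L^2}^2\ge c
 \qquad\text{for all }0<\nu\le\nu_0 .
\end{equation}
\end{theorem}

\begin{remark}
No relation between $S$ and $f$ is assumed, and $G$ may depend on $f$ and $\nu$ in any way. This is why \eqref{eq:lower} can be applied to a self-consistent field and to the rough, solution-dependent coefficients of the Landau operator.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We shall choose a large integer $m\ge j_0$ and work on $[0,T]$, where $T=4\tau_m\le t_0$. Implicit constants are independent of $m,j,\nu$ and $G$, and $o(1)$ denotes a quantity that tends to $0$ as $m\to\infty$, uniformly in everything else.

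Let $\nu\tau_m<a_m^2$. Let $N>m$ be the first index after $m$ with $\nu\tau_N\ge a_N^2$. By \textbf{(W1)} and \textbf{(W2)} it exists, and
\begin{equation}\label{eq:nu}
 \sqrt{\nu\tau_j}\lessapprox a_j\qquad\text{for }m\le j\le N .
\end{equation}

\smallskip
\noindent\textbf{Step 1: reduction to a variance.}
For $R>N$, keep only the waves $j\le R$ in \eqref{eq:Fw} and only the frequencies $|\xi|\le k_R$ in $G$. Then $f$ solves \eqref{eq:source} with the truncated field and with a flux that converges to $S$ in $L^2$ as $R\to\infty$. It suffices to prove \eqref{eq:lower} for the truncated fields, uniformly in $R$. We denote them again by $\Fw$, $G$ and $F$.

Let $\tilde f$ solve \eqref{eq:source} with flux $\nu\nabla_v\tilde f$ and datum $f_0$. Since $F$ is now bounded, $\tilde f$ decays rapidly in $v$. Lemma \ref{lem:chain}, applied to $f-\tilde f$, gives
\[
 \int_0^T\!\iint(\nabla_vf-\nabla_v\tilde f)\cdot(S-\nu\nabla_v\tilde f)\le0 .
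\]
Hence $\nu\int_0^T\|\nabla_v\tilde f\|_{L^2}^2\dd t$ is bounded by a multiple of the left-hand side of \eqref{eq:lower}.

Let $Z=(X,V)$ be the backward characteristic
\begin{equation}\label{eq:back}
 \mathrm dX=-V\dd s,\qquad
 \mathrm dV=-\cL(F(T-s,X),V)\dd s+\sqrt{2\nu}\dd W,\qquad Z_0=z .
\end{equation}
From now on, fields along $Z$ are evaluated at $(T-s,X_s)$. We have $\tilde f(T,z)=\EE f_0(Z_T)$, and \eqref{eq:back} preserves Lebesgue measure. This gives the identity of \cite{DE},
\begin{equation}\label{eq:FDR}
 2\nu\int_0^T\|\nabla_v\tilde f\|_{L^2}^2\dd t=\|f_0\|_{L^2}^2-\|\tilde f(T)\|_{L^2}^2
 =\int\EE|f_0(Z_T)-\tilde f(T,z)|^2\dd z .
\end{equation}
We now take $z$ independent of $W$ and uniformly distributed in
\[
 \cZ=\bigl\{(x,v):|x-x_*|\le\tfrac1m,\ |v-v_*|\le\tfrac1m,\ -2\tau_m\le Y(v)\le-\tau_m\bigr\}.
\]
The law of $Z_s$ has density at most $1/|\cZ|$, and $|\cZ|\approx m^{-5}T$. Thus, for $\phi\ge0$,
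\begin{equation}\label{eq:occupation}
 \EE\int_0^T\phi(s,Z_s)\dd s\lesssim m^5\sup_s\|\phi(s)\|_{L^1_{x,v}} .
\end{equation}

\smallskip
\noindent\textbf{Step 2: typical characteristics.}
Let $G_j$ be the part of $G$ with frequencies $|\xi|\le k_j^{1/6}$. By \eqref{eq:G} and Bernstein's inequality,
\begin{equation}\label{eq:Gj}
 \|G-G_j\|_{L^\infty_tL^2_x}\lesssim k_j^{-1/60},\qquad
 |\nabla_{t,x}G_j|\lesssim k_j^{5/12}.
\end{equation}
Write $Y_s=Y(V_s)$. We call $(z,W)$ \emph{typical} if, for all $m\le j\le N$,
\begin{gather}
 \int_0^T|G-G_j|\,\mathbf 1_{\{|Y_s|\le10\tau_j,\ |V_s-v_*|\le1\}}\dd s
 \le\tau_jk_j^{-3\delta},\label{eq:typ1}\\
 |W_s-W_{s'}|\le j^2\sqrt{\tau_j}\qquad\text{for }s,s'\in[0,T]\text{ with }|s-s'|\le4\tau_j .
 \label{eq:typ2}
\end{gather}
By \eqref{eq:occupation}, \eqref{eq:Gj} and Markov's inequality, \eqref{eq:typ1} fails with probability $O(m^5k_j^{3\delta-1/60})$. Condition \eqref{eq:typ2} fails with probability $O(\tau_j^{-1}e^{-cj^4})$. Since $3\delta<1/60$, the pair $(z,W)$ is typical with probability $1-o(1)$. Note that
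\begin{equation}\label{eq:small}
 \tau_jk_j^{-3\delta}\lesssim a_jk_j^{-\delta},\qquad
 j^2\sqrt{\nu\tau_j}\lessapprox a_j\lessapprox k_j^{-2\delta}\tau_{j+1}.
\end{equation}

Consider a typical pair. As long as $|Y_s|\le10\tau_m$ and $|V_s-v_*|\le1$, we have $X_s=x_*+o(1)$. Then $\Fw+G_m=F_0(x_*)+o(1)$ along $Z$, by \textbf{(W3)}, \eqref{eq:Gj} and the smoothness of $G_0$. With \eqref{eq:small} we deduce
\[
 V_s=V_0-gs+o(\tau_m),\qquad Y_s=Y_0+s+o(\tau_m).
\]
By continuity this holds on all of $[0,T]$. In particular $Z_s=(x_*,v_*)+o(1)$, and the first zero $s_*$ of $Y_s$ satisfies $\frac32\tau_m\le T-s_*\le4\tau_m$. We set
\[
 \sigma_m=T,\qquad \sigma_j=s_*+2\tau_j\quad(m<j\le N),
\]
and, for $s_*\le s\le\sigma_j$,
\[
 g_j=\cL(\Fw+G_j,V)\big|_{s=s_*},\qquad
 \tilde V^j_s=V_{s_*}-\int_{s_*}^s\cL(\Fw+G_j,V_r)\dd r .
\]
We claim that $g_j=g+o(1)$ and that, on $[s_*,\sigma_j]$,
\begin{equation}\label{eq:straight}
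 |Y_s|\le10\tau_j,\qquad |G_j|\lesssim1,\qquad |V-\tilde V^j|\lessapprox a_j,\qquad
 \frac{\mathrm d}{\mathrm ds}\tilde V^j=-g_j+O(k_j^{-\delta/3}).
\end{equation}

We argue by induction on $j$. Assume that $|Y_s|\le10\tau_j$ on $[s_*,\sigma_j]$, and that $|G_j-G_m|\le\sum_{m\le i<j}k_i^{-\delta}$ at time $s_*$. This is known for $j=m$. Then $g_j=g+o(1)$. On $[s_*,\sigma_j]$ the field $G_j$ varies by $O(k_j^{5/12}\tau_j)=O(k_j^{-3\delta})$, and $\Fw$ varies by $O(\tau_j^{9\delta/10})=O(k_j^{-\delta/3})$. Together with \eqref{eq:typ1}--\eqref{eq:small} this proves \eqref{eq:straight}, and consequently
\begin{equation}\label{eq:Y}
 Y_s=(1+o(1))(s-s_*)+o(\tau_{j+1})\qquad\text{on }[s_*,\sigma_j].
\end{equation}
If $j<N$, then $|Y_s|\le10\tau_{j+1}$ on $[s_*,\sigma_{j+1}]$. We average $|G_{j+1}-G_j|$ over this interval and use \eqref{eq:typ1} for $j$ and $j+1$. At time $s_*$ this gives $|G_{j+1}-G_j|\lessapprox k_j^{-3\delta}$, which closes the induction.

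\smallskip
\noindent\textbf{Step 3: the non-resonant waves.}
We divide the remaining time into the stages
\[
 I_N=[\sigma_N-\tfrac12\tau_N,\sigma_N],\qquad
 I_j=[\sigma_{j+1},\sigma_j]\quad(m\le j<N).
\]
Along a typical characteristic let
\[
 \psi_i(s)=k_i(n_i\cdot X_s-T+s),\qquad y_i(s)=n_i\cdot V_s-1,
\]
so that $\dot\psi_i=-k_iy_i$. The impulse of the $i$-th wave on an interval $I$ is
\[
 \mathcal I_i(I)=a_ik_i^{1/2}\int_I\cos\psi_i\;P_{n_i}(V_s)\dd s .
\]

Fix $j$, and consider an index $i$ with $k_i\ge k_j^{1-3\delta/2}$. Put $\tilde y_i=n_i\cdot\tilde V^j-1$. By \eqref{eq:straight} this function is monotone, with derivative $-\alpha_*+o(1)$. Suppose that $|\tilde y_i|\ge d$ on $I\subset I_j$, where $0<d\le\frac12$. We write
\[
 P_{n_i}(V)=\frac{y_i}{\tilde y_i}P_{n_i}(\tilde V^j)
 +O\Bigl(\frac{|V-\tilde V^j|}{|\tilde y_i|}\Bigr)
\]
and integrate the first term by parts. The function $P_{n_i}(\tilde V^j)/\tilde y_i$ has supremum and total variation $O(1/d)$ on $I$. Therefore
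\begin{equation}\label{eq:ibp}
 |\mathcal I_i(I)|\lesssim a_ik_i^{1/2}\Bigl(\frac1{k_id}+2^{Cj^2}a_j\log\frac1d\Bigr).
\end{equation}

By \textbf{(W4)} and \eqref{eq:Y}, on the whole stage $I_j$ we may take $d\approx\tau_i$ if $i<j$. We may take $d\approx\tau_{j+1}$ if $i>j$, and also if $i=j=N$. Summed over the indices $i<j$ under consideration, the first term of \eqref{eq:ibp} is
\[
 \lessapprox k_j^{-(1-3\delta/2)(1/2+2\delta)}\lesssim a_jk_j^{-\delta/4+3\delta^2}.
\]
Summed over the remaining indices just listed, it is $\lessapprox a_jk_j^{-\delta}$. The sum of the second terms is $\lessapprox a_jk_j^{-\delta/2}$.

We collect $G_j$ and the waves with $k_i<k_j^{1-3\delta/2}$ in a field $F_j^{\mathrm{low}}$. It is bounded along $Z$ on $I_j$. Its spatial Lipschitz constant is $\lessapprox k_j^{(1-3\delta/2)(1-\delta)}$, so that
\begin{equation}\label{eq:lip}
 \tau_j^2\,|\nabla_xF_j^{\mathrm{low}}|\lesssim k_j^{-2\delta/5}.
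\end{equation}
Using also \eqref{eq:typ1}, we arrive at the following formula for $[s,s']\subset I_j$:
\begin{equation}\label{eq:stage}
 \begin{aligned}
 V_{s'}-V_s={}&\sqrt{2\nu}\,(W_{s'}-W_s)-\int_s^{s'}\cL(F_j^{\mathrm{low}},V_r)\dd r\\
 &-\mathbf 1_{\{j<N\}}\mathcal I_j([s,s'])+O(a_jk_j^{-\delta/5}).
 \end{aligned}
\end{equation}

\smallskip
\noindent\textbf{Step 4: the resonant wave.}
Let $m\le j<N$, and let $t_j$ be the first zero of $y_j$ in $I_j$. By \textbf{(W4)} and \eqref{eq:Y} it exists, and $t_j=s_*+(1+o(1))\tau_j$. By \eqref{eq:straight},
\begin{equation}\label{eq:yj}
 y_j(s)=-(e\cdot g_j)(s-t_j)+O\bigl(k_j^{-\delta/3}|s-t_j|+2^{Cj^2}a_j\bigr)
 \qquad\text{on }I_j .
\end{equation}
Set $w_j=k_j^{-1/2+\delta/10}$. If $I\subset I_j$ does not meet $(t_j-w_j,t_j+w_j)$, then \eqref{eq:ibp} with $d\approx w_j$ gives
\begin{equation}\label{eq:off}
 \mathcal I_j(I)=O(a_jk_j^{-\delta/10}).
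\end{equation}
For $|s-t_j|\le w_j$, integration of \eqref{eq:yj} gives
\[
 \psi_j(s)=\psi_j(t_j)+\tfrac12k_j(e\cdot g_j)(s-t_j)^2+O(k_j^{-2\delta/15}),
\]
and $P_{n_j}(V_s)=(e^\perp\cdot V_{s_*})e+O(\tau_j)$ by \eqref{eq:P}. The two error terms contribute $O(a_jk_j^{-\delta/30})$ to the impulse, and what remains is a Fresnel integral. Thus $|\mathcal I_j(I)|\lesssim a_j$ for every interval $I\subset I_j$. If $I$ contains $[t_j-w_j,t_j+w_j]$, then
\begin{equation}\label{eq:kick}
 \mathcal I_j(I)=a_jc_j\cos(\varphi_j)\,e+O(a_jk_j^{-\delta/30}),
\end{equation}
where
\[
 \varphi_j=\psi_j(t_j)+\frac\pi4\sgn\alpha_*,\qquad
 c_j=(e^\perp\cdot V_{s_*})\sqrt{\frac{2\pi}{|e\cdot g_j|}},\qquad |c_j|\approx1 .
\]

We call a typical pair \emph{good} if $|\sin\varphi_j|\ge2^{-j}$ for all $m\le j<N$. Suppose that this fails for some $j$, and let $\ell=2^{-j}k_j^{-1/2}$. By \eqref{eq:yj}, for $|s-t_j|\le\ell$ the point $Z_s$ lies in the set where
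\[
 |v-v_*|\le1,\qquad |n_j\cdot v-1|\le C\ell,\qquad
 \bigl|\sin\bigl(k_j(n_j\cdot x-T+s)+\tfrac\pi4\sgn\alpha_*\bigr)\bigr|\le C2^{-j}.
\]
For each $s$ this set has measure $O(2^{-j}\ell)$, and $Z$ spends a time $2\ell$ in it. By \eqref{eq:occupation} this happens with probability $O(m^52^{-j})$. Hence $(z,W)$ is good with probability $1-o(1)$.

\smallskip
\noindent\textbf{Step 5: separation of two characteristics.}
Put $s_*=T$ if $Y_s$ has no zero, so that $s_*$ is a stopping time. By the strong Markov property,
\[
 \gamma=|I_N|^{-1/2}\int_{I_N}e\cdot\mathrm dW
\]
is a standard Gaussian variable. It is independent of $z$ and of the process
\[
 W^0_s=W_s-\gamma\,|I_N|^{-1/2}\,|I_N\cap[0,s]|\,e .
\]
We fix $(z,W^0)$ and consider two values $\gamma,\gamma'$ that give good pairs. The two characteristics $Z,Z'$ agree until $I_N$ begins. In particular they have the same $s_*,\sigma_j,g_j$ and $c_j$. We write $\Delta X=X'-X$, lifted to $\R^3$, and $\Delta V=V'-V$.

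Using only the first characteristic, define
\[
 \lambda_j=-a_jc_jk_j(t_j-\sigma_{j+1})\sin\varphi_j,\qquad
 r(\gamma)=\Bigl(q_{m-1}\sqrt{\nu\tau_N}\prod_{j=m}^{N-1}|\lambda_j|\Bigr)^{-1}.
\]
The choice of $a_j$ in \eqref{eq:Fw} gives
\begin{equation}\label{eq:lambda}
 8^j\lesssim\frac{q_{j-1}}{q_j}|\lambda_j|\lesssim16^j .
\end{equation}
Since $q_{N-1}\sqrt{\nu\tau_N}\ge1$, this implies $r(\gamma)\le1$. We now assume that
\begin{equation}\label{eq:annulus}
 \tfrac12r(\gamma)\le|\gamma'-\gamma|\le r(\gamma).
\end{equation}
Let $\bar d_N=\sqrt{\nu\tau_N}(\gamma'-\gamma)$ and $\bar d_j=\lambda_j\bar d_{j+1}$. Then $q_{m-1}|\bar d_m|\in[\frac12,1]$, and \eqref{eq:lambda} yields
\begin{equation}\label{eq:dbar}
 2^{-Cj^2}a_j\le|\bar d_j|\le16^{-j}a_j,\qquad
 2^{-Cj^2}\le q_j|\bar d_{j+1}|\lesssim8^{-j}.
\end{equation}
With $d_j=e\cdot\Delta V(\sigma_j)$, we claim that, for $j=N,\dots,m$,
\begin{equation}\label{eq:cone}
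 \Bigl|\log\frac{d_j}{\bar d_j}\Bigr|\le2^{1-j},\qquad
 |\Delta V(\sigma_j)-d_je|\le2^{-j}|d_j|,\qquad
 |\Delta X(\sigma_j)|\le5\tau_j|d_j| .
\end{equation}

At the beginning of $I_j$ we have $|\Delta V|+\tau_j^{-1}|\Delta X|\lesssim a_j$. This is trivial for $j=N$, and otherwise follows from the induction hypothesis. We subtract the two versions of \eqref{eq:stage}. The Brownian increments cancel, except on $I_N$, where they add a linear drift of total size $\bar d_Ne$. By \eqref{eq:lip}, the field $F_j^{\mathrm{low}}$ contributes at most
\[
 Ck_j^{-2\delta/5}\sup_{I_j}\bigl(|\Delta V|+\tau_j^{-1}|\Delta X|\bigr).
\]
All other terms are $O(a_j)$. Hence the supremum is $O(a_j)$, and this contribution is $O(a_jk_j^{-2\delta/5})$. For $j=N$ we obtain
\[
 \Delta V(s)=\frac{|I_N\cap[0,s]|}{|I_N|}\,\bar d_Ne+O(a_Nk_N^{-\delta/5}),
\]
and \eqref{eq:cone} follows from \eqref{eq:dbar}.

Now let $j<N$. By \eqref{eq:yj} and $|\Delta V|\lesssim a_j$, the two resonance times satisfy $|t_j'-t_j|\lessapprox a_j$. Thus $|\psi_j'(t_j')-\psi_j'(t_j)|\lessapprox k_ja_j^2\lessapprox k_j^{-2\delta}$, where primes refer to $Z'$. For $s\in I_j$, formulas \eqref{eq:off} and \eqref{eq:kick} give
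\begin{equation}\label{eq:jump}
 \Delta V(s)=\Delta V(\sigma_{j+1})+O(a_jk_j^{-\delta/30})+
 \begin{cases}
  0,& s\le t_j-2w_j,\\
  -a_jc_j(\cos\varphi_j'-\cos\varphi_j)\,e,& s\ge t_j+2w_j .
 \end{cases}
\end{equation}
We integrate the first case, use $|\Delta V|\lesssim a_j$ on $[t_j-2w_j,t_j]$, and recall that $k_j\tau_ja_j\lessapprox1$. With the induction hypothesis and \eqref{eq:dbar}, this gives
\[
 \varphi_j'-\varphi_j=k_jn_j\cdot\Delta X(t_j)+O(k_j^{-\delta})
 =-k_j(t_j-\sigma_{j+1})\,d_{j+1}\bigl(1+O(4^{-j})\bigr).
\]
This is $O(8^{-j})$ by \eqref{eq:dbar}, whereas $|\sin\varphi_j|\ge2^{-j}$. Taylor's formula gives
\[
 -a_jc_j(\cos\varphi_j'-\cos\varphi_j)=\lambda_jd_{j+1}\bigl(1+O(4^{-j})\bigr).
\]
By \eqref{eq:lambda} and \eqref{eq:dbar}, the other two terms in \eqref{eq:jump} are $O(8^{-j}|\lambda_jd_{j+1}|)$. This proves the first two bounds in \eqref{eq:cone}. The third follows by integrating $\Delta V$ over $I_j$, since $|I_j|\le4\tau_j$ and $w_ja_j=o(\tau_j|d_j|)$. The claim is proved.

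We take $j=m$ in \eqref{eq:cone}. Both $Z_T$ and $Z_T'$ equal $(x_*,v_*)+o(1)$, so
\[
 f_0(Z_T')-f_0(Z_T)=d_m\bigl(e\cdot\nabla_vf_0(x_*,v_*)+o(1)\bigr).
\]
For large $m$, any two good values that satisfy \eqref{eq:annulus} therefore satisfy
\begin{equation}\label{eq:gap}
 |f_0(Z_T')-f_0(Z_T)|\ge2\epsilon_0,\qquad
 \epsilon_0:=\frac{|e\cdot\nabla_vf_0(x_*,v_*)|}{8q_{m-1}}>0 .
\end{equation}

\smallskip
\noindent\textbf{Step 6: conclusion.}
For fixed $(z,W^0)$, let $\Gamma$ be the set of good values $\gamma$ with $|f_0(Z_T)-\tilde f(T,z)|<\epsilon_0$. By \eqref{eq:gap}, every $\gamma\in\Gamma$ is the centre of an interval of radius at most $1$, at least half of which lies outside $\Gamma$. The Vitali covering lemma gives
\[
 |[-2,2]\setminus\Gamma|\ge\tfrac1{10}\,|[-1,1]\cap\Gamma| .
\]
Hence $|[-2,2]\setminus\Gamma|\ge\frac2{11}$, and the Gaussian measure of $\Gamma$ is at most $1-\frac1{200}$.

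We finally fix $m$ so large that all the estimates above hold and $(z,W)$ is good with probability at least $1-\frac1{400}$. Then
\[
 \PP\bigl(|f_0(Z_T)-\tilde f(T,z)|\ge\epsilon_0\bigr)\ge\tfrac1{400}.
\]
So the right-hand side of \eqref{eq:FDR} is at least $\epsilon_0^2|\cZ|/400$. This number does not depend on $\nu$, $R$ or $G$. By Step 1, the theorem holds with $\nu_0=a_m^2/(2\tau_m)$.
\end{proof}

\section{Anomalous entropy production}\label{sec:main}

It remains to combine the two theorems. Lemma \ref{lem:avg} shows that the field radiated by a bounded family is one of the perturbations allowed in Theorem \ref{thm:lower}.

\begin{theorem}\label{thm:main}
Let $f_0\in C^1(\T^3\times\R^3)$ be positive, with $\jb v^pf_0$ bounded for every $p$. Let $\bar F_0$ be a smooth field such that $(f_0,\bar F_0)$ satisfies \eqref{eq:gauss}. For every $0<\alpha<1/200$ and $\eta>0$ there is a field $F_0$, satisfying \eqref{eq:gauss} and
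\[
 \|F_0-\bar F_0\|_{C^\alpha}\le\eta,
\]
with the following properties.
\begin{enumerate}[(a)]
 \item Every bounded family $(f^\nu,F^\nu)$ on $[0,T_0]$ with data $(f_0,F_0)$ satisfies
 \[
  \liminf_{\nu\to0}\ \nu\int_0^t\cD(f^\nu)\dd s
  =\liminf_{\nu\to0}\bigl(\cH(f_0)-\cH(f^\nu(t))\bigr)>0
  \qquad\text{for all }t\in(0,T_0].
 \]
 \item If $(f_0,\bar F_0)$ is planar, then a bounded family with data $(f_0,F_0)$ exists.
\end{enumerate}
\end{theorem}

\begin{remark}
For planar data the theorem is unconditional. For other data it assumes the uniform bounds \eqref{eq:bounds}, which we do not prove. We also do not prove that the entropy production converges without passing to a subsequence, as postulated in \cite{Ey}. No attempt was made to optimise the exponent $1/200$. The resonance $n\cdot v=1$ involves particles faster than light. Such particles are present in the non-relativistic system considered in \cite{DL,Ey}, for instance in every Maxwellian, but our argument says nothing about the relativistic system.
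\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $(x_*,v_*)$ and $e$ as in \eqref{eq:point}. Let $G_0=\bar F_0+(\epsilon e,0)$, where $\epsilon$ is small and such that $e\cdot\cL(G_0(x_*),v_*)\ne0$. Choose $\varsigma$ so that $\varsigma\beta_*\,e\cdot\cL(G_0(x_*),v_*)>0$. By \textbf{(W3)}, for large $j_0$ the field $F_0=G_0+\Fw(0)$ is resonant and $\|F_0-\bar F_0\|_{C^\alpha}\le\eta$. The perturbation is planar and divergence-free, and the evolution of $F_0$ under \eqref{eq:maxwell} with $J=0$ is bounded. Thus (b) follows from Theorem \ref{thm:exist}.

To prove (a), consider a bounded family. Its currents are uniformly bounded, so $F^\nu$ is bounded in $L^\infty_tL^2_x$. By \eqref{eq:coeff} and Lemma \ref{lem:H}, the flux $S^\nu=\nu(A[f^\nu]\nabla_vf^\nu-b[f^\nu]f^\nu)$ satisfies
\begin{equation}\label{eq:flux}
 \nu^{-1}\int_0^t\|S^\nu\|_{L^2}^2\dd s\lesssim\nu\int_0^t\|\nabla_vf^\nu\|_{L^2}^2\dd s+\nu\lesssim1 .
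\end{equation}
Lemma \ref{lem:avg}, with $S=S^\nu-\cL(F^\nu,v)f^\nu$, bounds $J^\nu$ in $L^2_tH^{1/10}_x$. The field $G^\nu=F^\nu-\Fw$ solves \eqref{eq:maxwell} with current $J^\nu$ and the smooth datum $G_0$. Hence it satisfies \eqref{eq:G} with $K$ independent of $\nu$.

Fix $t\in(0,T_0]$. For small $\nu$, Theorem \ref{thm:lower}, \eqref{eq:flux} and \eqref{eq:H} give
\[
 c\lesssim\nu\int_0^t\|\nabla_vf^\nu\|_{L^2}^2\dd s+\nu
 \lesssim\nu\int_0^t\cD(f^\nu)\dd s+\nu ,
\]
where $c>0$ depends on $t$ but not on $\nu$. The equality in (a) is \eqref{eq:H}.
\end{proof}

We close with the behaviour of the limit. As predicted in \cite{Ey}, the anomaly affects the entropy but not the energy.

\begin{coro}
Let $(f^\nu,F^\nu)$ be a bounded family as in Theorem \ref{thm:main}. Every sequence $\nu\to0$ has a subsequence along which $F^\nu\to F$ in $C([0,T_0];L^2)$ and $f^\nu(t)\rightharpoonup f(t)$ in $L^2$ for all $t$. The limit is a weak solution of the Vlasov--Maxwell system. It conserves mass and total energy, while
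\[
 \cH(f(t))<\cH(f_0)\qquad\text{for all }t\in(0,T_0].
\]
\end{coro}

\begin{proof}
The convergence follows from \eqref{eq:G}, \eqref{eq:bounds} and the equation, by the Arzel\`a--Ascoli theorem. It allows us to pass to the limit in $\cL(F^\nu,v)f^\nu$, and $S^\nu\to0$ in $L^2$ by \eqref{eq:flux}. The limit satisfies \eqref{eq:bounds}, so we may test its equation with $1$ and $\frac12|v|^2$. Mass is conserved, and the kinetic energy changes by $\int_0^t\!\int E\cdot J$. Since $J\in L^2$, the field energy $\frac12\|F\|_{L^2}^2$ changes by the opposite amount.

Finally, $\cH$ is convex and strongly continuous on the set $\{0\le f\le M\jb v^{-10}\}\subset L^2$, so it is weakly lower semicontinuous there. The strict inequality follows from Theorem \ref{thm:main}(a).
\end{proof}

\end{document}
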